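# Contracting self-similar groups satisfy the Farrell–Jones conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every faithful contracting self-similar group satisfies the K- and L-theoretic Farrell–Jones conjectures, with coefficients in additive categories and with finite wreath products. Bartholdi proved the conjectures for bounded groups, and for contracting groups whose universal contracting cover already satisfies them with wreath products. We remove the hypothesis on the cover.

## 1. Introduction

A group *satisfies FJ* if its K- and L-theoretic assembly maps for the family of virtually cyclic subgroups are isomorphisms in all degrees, for all additive coefficient categories. It *satisfies FJw* if all its wreath products with finite permutation groups satisfy FJ. Throughout, K-theory is nonconnective and $L=L^{\langle-\infty\rangle}$.

A homomorphism $G\to\Gamma\wr\mathrm{Sym}(X)$ consists of an action of $G$ on $X$ and *sections* $g|_v\in\Gamma$ with $(gh)|_v=g|_{hv}\,h|_v$. A *self-similar group* is a group with a homomorphism $\phi:G\to G\wr\mathrm{Sym}(\mathsf A)$, where $\mathsf A$ is finite. Iteration gives maps $\phi^n:G\to G\wr \mathrm{Sym}(\mathsf A^n)$ and an action on the tree $\mathsf A^*$. The group is *faithful* if this action is faithful. It is *contracting* if there is a finite $N\subset G$ such that, for each $g$ and all large $n$, all sections of $\phi^n(g)$ lie in $N$.

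### Previous results

Bartholdi [B] proved FJ for bounded self-similar groups. He also proved it for faithful contracting groups generated by their nucleus, provided that the finitely presented universal contracting cover satisfies FJw.

Later work supplies more covers to which his argument applies. Nekrashevych [N2] showed that virtually free contracting covers correspond to one-dimensional limit spaces. Bartels and Bestvina [BB] proved the conjectures for mapping class groups. Virtually nilpotent groups are treated directly in [BFL]. To my knowledge, the general contracting case has remained open.

### New results

**Theorem A.** *Every faithful contracting self-similar group satisfies FJw.*

There is no hypothesis on the cover, the activity, or the limit space. In particular, the theorem applies to the iterated monodromy group of every expanding self-covering of a compact metric space (see [N1]). Faithfulness cannot simply be omitted, since the trivial $\phi$ makes every group contracting.

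We prove a more general statement that needs no self-similarity.

**Theorem B.** *Let $G$ be a group. Suppose that for every finite $S\subset G$ there is an integer $\alpha$ such that, for infinitely many integers $R$, there exist:*

1. *a group $\Gamma$, a normal subgroup $\Gamma'$ of index at most $\alpha$, and a symmetric set $N\subset\Gamma$ with $|N|\le\alpha$ and $N\cap\Gamma'=\{1\}$;*
2. *a set $X$ with $|X|\le R^\alpha$, and an injective homomorphism $G\to\Gamma\wr\mathrm{Sym}(X)$ under which all sections of elements of $S^{2R}$ lie in $N$.*

*Then $G$ satisfies FJw.*

*Proof of Theorem A from Theorem B.* Take $\Gamma=G$, and enlarge $N$ so that it is symmetric and contains $1$. Faithfulness makes $G$ residually finite, which gives $\Gamma'$. It also makes each $\phi^n$ injective.

Choose $n_0$ and $n_S$ so that the sections of $N^2$ at level $n_0$, and those of $S$ at level $n_S$, lie in $N$. By induction, the sections of $S^{2^j}$ at level $n_S+jn_0$ lie in $N$. The size of this level is polynomial in $R=2^{j-1}$. ∎

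The hypothesis of Theorem B passes to subgroups. It also passes to $G\wr P$ for $P\le \mathrm{Sym}(k)$, on replacing $X$ by $\{1,\dots,k\}\times X$. FJ passes to directed unions, holds for virtually finitely generated abelian groups, and obeys the transitivity principle [BFL]. It therefore suffices to prove the following statement.

> For finitely generated $G$ as in Theorem B, the assembly maps for the family $\mathcal F$ of virtually finitely generated abelian subgroups are isomorphisms.

### Method and credits

We follow the transfer-and-flow strategy of Farrell and Jones, as developed in [BLR, BL, We]. In place of a geodesic flow we use the flow on *all* Lipschitz paths in a Rips complex. A transfer to this flow space exists for any group (§6).

This flow space is infinite-dimensional, so the known long thin covers are unavailable. In §§2–4 we use contraction to construct a sparse set of markers such that every unmarked path is governed by a virtually abelian subgroup. In §5 we show that this is enough.

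Several ingredients come from elsewhere.

- Orbit capacity, and the use of entropy to bound dimension, come from mean dimension theory [LW].
- The exponential random shifts in Lemma 2.3 come from [MPX].
- The halving arguments in §3 are adapted from learning theory [Li].
- The Mayer–Vietoris argument in §5 is in the spirit of [RTY, GWY].
- Bunke, Kasprowski and Winges [BKW] observed that K-theoretic transfers need no dimension bound on the fibre.

### Notation

Let $\Lambda=\bigsqcup_{H\in\mathcal F}G/H$. Let $W$ be the simplex of finitely supported probability measures on $\Lambda$, with the $\ell^1$-metric. Its barycentric subdivision is a model for $E_{\mathcal F}G$. Let $W_D\subset W$ consist of the measures supported on at most $D$ points.

For a finitely supported function $\psi\geq0$ with values $\psi_{(1)}\ge\psi_{(2)}\ge\cdots$, put $\operatorname{gap}_i\psi=\psi_{(i)}-\psi_{(i+1)}$. When this is positive, let $\operatorname{top}_i\psi$ be the set of points carrying the $i$ largest values.

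In the supremum norm, $\operatorname{gap}_i$ is $2$-Lipschitz, and $\operatorname{top}_i$ is unchanged by perturbations smaller than half the gap. If the support has at most $D$ points, then $\operatorname{gap}_i\psi\ge\max\psi/D$ for some $i\le D$.

## 2. Sparse subsets of flows

Let $\Phi$ be a continuous flow on a compact metrizable space $Z$. For closed $F\subset Z$ define
$$\operatorname{cap}F=\inf_{T>0}\frac1T\sup_{z\in Z}\operatorname{Leb}\{t\in[0,T]:\Phi_tz\in\Phi_{[0,1]}F\}.$$
By subadditivity in $T$, the infimum is the limit as $T\to\infty$. Hence $\operatorname{cap}(F\cup F')\le\operatorname{cap}F+\operatorname{cap}F'$.

If $\operatorname{cap}F<\eta$, then some closed neighbourhood of $F$ also has capacity less than $\eta$. Indeed, for fixed $T$ the measure above is upper semicontinuous in $z$. As closed neighbourhoods shrink to $F$, it decreases to its value for $F$. By compactness, the suprema converge too.

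A closed invariant set $Z'\subset Z$ is *reached at cost $\eta$* if some closed set of capacity at most $\eta$ meets every orbit outside $Z'$. The costs of successive reductions add.

**Lemma 2.1.** *If a closed set $A$ contains no full orbit, there is a continuous $\tau:Z\to[0,\infty)$ such that $\tau(\Phi_tz)=\tau(z)+t$ whenever $\Phi_{[0,t]}z\subset A$.*

*Proof.* By compactness, some neighbourhood of $A$ contains only orbit segments of bounded length. Choose a continuous $\chi:Z\to[0,1]$ supported there and equal to $1$ on $A$. Put
$$\tau(z)=\int_0^\infty\min_{0\le s\le u}\chi(\Phi_{-s}z)\,du.\qquad∎$$

Say that $A$ *has $\ell$-gaps* if every orbit misses $A$ during some closed time interval of length $\ell$.

**Lemma 2.2.** *Let $A_1,\dots,A_M$ be closed sets with $\ell$-gaps. Suppose every orbit segment of length $\ell$ meets at most $k$ of them. Then a closed set of capacity at most $k/\ell$ meets every orbit that meets $\bigcup A_j$.*

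*Proof.* The set $\Phi_{[0,\ell]}A_j$ contains no full orbit. Let $\tau_j$ be its function from Lemma 2.1, and put
$$F=\bigcup_j\{\Phi_{-\tau_j(z)}z:z\in A_j\}.$$
This set is compact and meets the required orbits.

Every visit of an orbit to $F$ occurs at a time $t-\tau_j(\Phi_tz)$, where $t$ is a time of visit to $A_j$. All visits to $A_j$ within one interval of length $\ell$ give the same such time. So an orbit visits $F$ at most $kT/\ell+O(1)$ times during a time $T$. ∎

**Lemma 2.3.** *Let $g_1,\dots,g_M:Z\to\mathbb R$ be continuous, and let $a,\delta>0$. Suppose that each $\{g_j\ge a/2\}$ has $\ell$-gaps. Suppose also that $Z$ is covered by at most $e^H$ sets, on each of which every function*
$$\bar g_j(z)=\max_{0\le t\le\ell}g_j(\Phi_tz)$$
*varies by at most $\delta$. Let $k$ be a positive integer with*
$$e^H\bigl(6\delta\log(4M)/a\bigr)^k\le\tfrac12 .$$
*Then the union of the orbits along which all $g_j\le a$ is reached at cost $k/\ell$.*

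*Proof.* Let $\xi_1,\dots,\xi_M$ be independent exponential variables of rate $\beta=2\log(4M)/a$. With probability at least $3/4$, all are at most $a/2$.

For fixed reals $x_j$, the probability that more than $k$ of the numbers $x_j+\xi_j$ lie within $3\delta$ of their maximum is at most $(3\beta\delta)^k$. To see this, condition on which $k$ numbers are largest and on the values of all the others. Let $y$ be the largest of those other values. The top $k$ numbers are then independent. By memorylessness, each is at most $y+3\delta$ with probability at most $3\beta\delta$.

Apply this to $x_j=\bar g_j(z_0)$, for one point $z_0$ in each covering set. A union bound gives fixed numbers $\xi_j\in[0,a/2]$ with the following property: for every $z$, at most $k$ of the numbers $\bar g_j(z)+\xi_j$ lie within $\delta$ of their maximum.

Define closed sets
$$A_j=\{z: g_j(z)\ge a/2,\ \ g_j(z)+\xi_j\ge g_i(\Phi_tz)+\xi_i-\delta\ \text{ for all } i \text{ and all } |t|\le\ell\}.$$
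They have $\ell$-gaps. If $\Phi_{[0,\ell]}z$ meets $A_j$, then $\bar g_j(z)+\xi_j$ is within $\delta$ of the maximum. So this segment meets at most $k$ of the $A_j$.

Finally, consider an orbit on which some $g_i$ exceeds $a$. Choose $j$ and a point of the orbit where $g_j+\xi_j$ exceeds $a$ and is within $\delta$ of its supremum over all indices and times. This point lies in $A_j$. Now apply Lemma 2.2. ∎

## 3. Systems of slow curves

In this section $R$ is large, and implicit constants do not depend on $R$. Let $(B,d)$ be a compact metric space of diameter at most $1$, with a $1/R$-dense subset $\Sigma$ of size $R^{O(1)}$.

A *system of $m$ curves* on a compact flow $Z$ assigns to each $z$ a nonempty set $\mathcal C(z)$ of at most $m$ curves $\mathbb R\to B$, each $1/R$-Lipschitz, such that
$$\mathcal C(\Phi_tz)=\{c(t+\cdot):c\in\mathcal C(z)\}.$$
Let $d_T(z,z')$ be the Hausdorff distance between $\mathcal C(z)$ and $\mathcal C(z')$ for the supremum metric on $[0,T]$. We require every $d_T$ to be continuous. Call $Z$ *$(T,H,\varepsilon)$-small* if it is covered by at most $e^H$ sets of $d_T$-diameter at most $\varepsilon$.

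Throughout the section, $m$, $T'$ and $\ell\le T$ are positive integers of size $R^{O(1)}$. We assume that $Z$ is $(3T,H,\varepsilon)$-small, with $H\ge\log R$ and $\varepsilon\ge1/R$. Put $r=\lceil\log^2R\rceil$.

**Lemma 3.1.** *At cost $O(H/(\ell\log R))$ one reaches a set $Z'$ with the following property. Let $z\in Z'$ and $c\in\mathcal C(z)$. Let $t$ be an integer with $|t|\le T'$, and let $I\subset\{0,\dots,T\}$ have at most $r$ elements. Then there are $c'\in\mathcal C(z)$ and an integer $s\in[0,2\ell)$ such that*
$$d\bigl(c(t+q),c'(s+q)\bigr)\le\varepsilon R^{3/100}\qquad(q\in I).$$

*Proof.* Put $b=\lceil R^{1/100}\rceil$ and $a=b\varepsilon$. Choose $k_0=O(1)$ with $b^{k_0}>T'$. We use the set of lags
$$\mathcal Q=\{T'\}\cup\{-2\ell b^i:0\le i<k_0\}.$$
For nonempty $I$ as in the statement, $\sigma:I\to\Sigma$ and $Q\in\mathcal Q$, define
$$u_\sigma(z)=\min_{c\in\mathcal C(z)}\max_{q\in I}d(c(q),\sigma(q)),\qquad g_{\sigma,Q}(z)=\min_{0\le s\le\ell}u_\sigma(\Phi_{Q+s}z)-u_\sigma(z).$$
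The number $M$ of functions $g_{\sigma,Q}$ satisfies $\log M=O(\log^3R)$.

The set $\{g_{\sigma,Q}\ge a/2\}$ has $\ell$-gaps. Otherwise some orbit visits it in every closed interval of length $\ell$. From a visit at time $t$ we could pass to a visit in $[t+Q,t+Q+\ell]$, which increases $u_\sigma$ by at least $a/2$. Repeating this contradicts $u_\sigma\le1$.

Specify covering sets containing $z$ and each $\Phi_Qz$, for $Q\in\mathcal Q$. This divides $Z$ into $e^{O(H)}$ sets, on each of which all $\bar g_{\sigma,Q}$ vary by at most $2\varepsilon$. Since $12\log(4M)/b\le R^{-1/200}$, Lemma 2.3 applies with $k=O(H/\log R)$. Let $Z'$ be the resulting set.

For $z\in Z'$, the inequalities $g_{\sigma,Q}\le a$ permit the following step. Given $c\in\mathcal C(z)$, an integer $t$ and a lag $Q$, there are $c'\in\mathcal C(z)$ and an integer $t'\in[t+Q,t+Q+\ell]$ with
$$d(c(t+q),c'(t'+q))\le a+3/R\le2a\qquad(q\in I).$$
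Here $\sigma$ is obtained by rounding $c(t+\cdot)$ to $\Sigma$, and the resulting time is rounded to an integer.

If $t<0$, first take a step with lag $T'$. Then, while $t\ge2\ell$, use the lag $-2\ell b^i$ for the largest $i$ with $2\ell b^i\le t$. The time stays nonnegative and decreases by at least $\ell b^i$, so each $i$ is used at most $2b$ times. The total error is $O(b^2\varepsilon)\le\varepsilon R^{3/100}$. ∎

**Lemma 3.2.** *If $T'=3JT$ with $J$ an integer, then $Z'$ is $\bigl(3JT,\ H+O(mJ\log^3R),\ \varepsilon R^{4/100}\bigr)$-small.*

*Proof.* Fix one of the original covering sets and a point $z_0$ in it. Let $\mathcal T$ be the set of words $(c(s+q))_{0\le q\le T}$, for $c\in\mathcal C(z_0)$ and integers $s\in[0,2\ell)$. Then $|\mathcal T|\le2m\ell<2^r$.

Let $z\in Z'$ lie in the same covering set. Let $\pi$ be a word $(c(t+q))_{0\le q\le T}$ rounded to $\Sigma$, where $c\in\mathcal C(z)$ and $t\in[0,T']$ is an integer. Put $a=3\varepsilon R^{3/100}$. Write $\mathcal T(\pi,I)$ for the set of words in $\mathcal T$ that are $a$-close to $\pi$ on $I$. By Lemma 3.1 and the bound $d_{3T}(z,z_0)\le\varepsilon$, this set is nonempty whenever $|I|\le r$.

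Start with $I=\emptyset$. Keep adding a position as long as some position cuts $\mathcal T(\pi,I)$ to at most half its size. The process stops with $|I|<r$. Call $(I,\pi|_I)$ the *code* of $\pi$. There are $\exp O(\log^3R)$ possible codes.

Suppose $\pi$ and $\pi'$ have the same code. At each position $q$, more than half of the words in $\mathcal T(\pi,I)=\mathcal T(\pi',I)$ are $a$-close to $\pi(q)$, and more than half are $a$-close to $\pi'(q)$. Hence $d(\pi(q),\pi'(q))\le2a$.

Now list the curves of $z$ as an $m$-tuple, with repetitions if needed. Record the covering set of $z$ and, for each curve, its codes at the times $0,T,\dots,(3J-1)T$. Points with the same record have $d_{3JT}$-distance at most $2a+4/R\le\varepsilon R^{4/100}$. ∎

Call a curve $c$ *$(T,\Delta)$-almost periodic* if there are integers $0=P_0<P_1<\dots<P_k$, with $T/5\le P_k\le T/4$ and $P_{i+1}-P_i\le\Delta$, such that
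$$d\bigl(c(t+P_j-P_i),c(t)\bigr)\le\tfrac1{100}\qquad\text{for all } i,j \text{ and all } |t|\le T/4.$$

**Lemma 3.3.** *Suppose $m=1$, $T'=T$, $\ell\le T/100$ and $\varepsilon\le R^{-4/100}$. Then every curve of $Z'$ is $(T,2\ell)$-almost periodic.*

*Proof.* Put $a=R^{-1/100}$, $\theta=ra$ and $\mathcal I=\mathbb Z\cap[-T/2,-T/4]$. For $t\in\mathcal I$ let $\pi_t=(c(t+q))_{0\le q\le T}$. A *block* is a set of $2\ell$ consecutive elements of $\mathcal I$. By Lemma 3.1 and the invariance of $Z'$, any $\pi_t$ can be matched within $a$, on any $r$ positions, by a word from any given block.

We construct constraints $(q_i,b_i)\in\{0,\dots,T\}\times B$ inductively, maintaining two properties after $j$ steps:

- the set $\mathcal I_j=\{t\in\mathcal I:d(\pi_t(q_i),b_i)\le\theta\text{ for all }i\le j\}$ has at most $2^{-j}|\mathcal I|$ elements;
- some $s_j\in\mathcal I$ satisfies these constraints with the smaller tolerance $ja$.

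Suppose $j<r$. The set $\mathcal I'$ of times satisfying the constraints with tolerance $(j+1)a$ meets every block. If $\pi_t$ is everywhere $2\theta$-close to $\pi_{s_j}$ for all $t\in\mathcal I'$, stop.

Otherwise choose $t\in\mathcal I'$ and $q_{j+1}$ such that $\pi_t(q_{j+1})$ and $\pi_{s_j}(q_{j+1})$ are more than $2\theta$ apart. The $\theta$-balls about these two points are disjoint. So one of the points, taken as $b_{j+1}$, gives $|\mathcal I_{j+1}|\le|\mathcal I_j|/2$. Take $s_{j+1}=t$ or $s_{j+1}=s_j$ accordingly.

We cannot reach $j=r$, since $\mathcal I_r$ would be nonempty while $2^r>|\mathcal I|$. When we stop, write $\mathcal I'=\{t_0<\dots<t_k\}$ and put $P_i=t_i-t_0$. The gaps are at most $2\ell$, and $T/4\geq P_k\ge T/4-4\ell\ge T/5$. Each interval $[t_i,t_i+T]$ contains $[-T/4,T/4]$. Hence the distances in the definition are at most $4\theta+2/R\le1/100$. ∎

## 4. The flow space

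### 4.1. Paths and their coordinates

For a finite symmetric set $S\subset G$ containing $1$, put
$$E_S(G)=\{x:G\to[0,1]\ :\ \max x=1,\ \ g^{-1}h\in S\text{ for all }g,h\in\operatorname{supp}x\}.$$
This is a version of the Rips complex. It carries the supremum metric and the left translation action. If $\|x-y\|<1$ and $x(g)=1$, then $g\in\operatorname{supp}y$.

Let $FS_S$ be the space of all $1$-Lipschitz paths $c:\mathbb R\to E_S(G)$, with
$$\Phi_tc=c(t+\cdot),\qquad d_{FS}(c,c')=\sup_t2^{-|t|}\|c(t)-c'(t)\|.$$
The action of $G$ is isometric and proper. By Arzelà–Ascoli, the set $\{c:c(0)(1)=1\}$ is compact, and it meets every $G$-orbit. So $\Omega=G\backslash FS_S$ is a compact metrizable flow. We identify subsets of $\Omega$ with $G$-invariant subsets of $FS_S$.

Assume that $S$ generates $G$, and take the data of Theorem B for a large $R$. Implicit constants may depend on $S$ and $\alpha$. Put $E=E_N(\Gamma)$ and $B=\Gamma'\backslash E$. Since $\Gamma'$ is normal and $N\cap\Gamma'=\{1\}$, the supports of $x$ and $hx$ are disjoint for $1\ne h\in\Gamma'$. Thus
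$$\|hx-x\|=1\qquad(x\in E,\ 1\ne h\in\Gamma').\tag{1}$$
The space $B$ is covered by the images of at most $\alpha$ compact subsets of cubes of dimension at most $\alpha$. So it has a $1/R$-dense subset of size $R^{O(1)}$.

**Lemma 4.1.** *There are maps $p_v:E_S(G)\to E$, for $v\in X$, such that $p_{gv}(gx)=g|_v\,p_v(x)$, and $\|p_vx-p_vy\|\le\|x-y\|/R$ whenever $\|x-y\|<1$.*

*Proof.* Put $\pi_v(g)=g|_{g^{-1}v}$. The section identity gives $\pi_{hv}(hg)=h|_v\,\pi_v(g)$. It also gives $\pi_v(gs)\in\pi_v(g)N$ for $s\in S^{2R}$. Define
$$l(x,g)=\min_{h\in\operatorname{supp}x}\bigl(|h^{-1}g|_S+1-x(h)\bigr).$$

If $\|x-y\|=\delta<1$, then $l(y,g)\le l(x,g)+\delta$. This is clear when a minimizing $h$ for $x$ lies in $\operatorname{supp}y$. Otherwise $x(h)\le\delta$. In that case use an $h_1$ with $y(h_1)=1$; it lies in $\operatorname{supp}x$, so $|h_1^{-1}g|_S\le|h^{-1}g|_S+1$.

Now set
$$p_v(x)(\gamma)=\max\{(1-l(x,g)/R)_+:\pi_v(g)=\gamma\},$$
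where an empty maximum is $0$. Any two elements $g,g'$ that contribute positively satisfy $g^{-1}g'\in S^{2R}$, and the value $1$ is attained. Hence $p_v(x)\in E$. The two asserted properties follow from those of $\pi_v$ and $l$. ∎

Write $c_v=p_v\circ c$ and $J=R^{\alpha+1}$. The projections to $B$ of the paths $\gamma c_v$, for $\gamma\in\Gamma$ and $v\in X$, form a system of $J$ curves on $\Omega$.

**Lemma 4.2.** *Put $T=J^{23}$ and $\Delta=2J^4$. At cost $O(1/\log R)$ one reaches a set $Z\subset\Omega$ all of whose curves are $(T,\Delta)$-almost periodic.*

*Proof.* For a path $c$, choose $g_k\in G$ with $c(k/2)(g_k)=1$, and translate so that $g_0=1$. Then $g_k^{-1}g_{k+1}\in S$. For $|t-k/2|\le1/2$, a path of length at most $3/2$ joins $c(t)$ to the characteristic function $\mathbf 1_{g_k}$. So paths with the same $g_k$ have coordinates $c_v(t)$ within $3/R$ of each other. Counting the sequences $(g_k)$ shows that $\Omega$ is $(3J^3,O(J^3),3/R)$-small.

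Apply Lemmas 3.1 and 3.2 twenty times, always with $\ell=J^3$. The parameter $H$ remains $O(J^3)$, so each application costs $O(1/\log R)$. We reach a set $Z_1$ that is $(3T,O(J^3),3R^{-1/5})$-small.

The set $\mathcal P=\bigcup_{z\in Z_1}\mathcal C(z)$ is a compact flow of curves. It carries the tautological system with $m=1$. Comparing with the at most $J$ curves of one point in each covering set shows that $\mathcal P$ is $(3T,O(J^3),6R^{-1/5})$-small.

Apply Lemmas 3.1 and 3.3 to $\mathcal P$ with $\ell=J^4$. We obtain a closed set $F_{\mathcal P}$ of capacity $O(1/(J\log R))$ that meets the orbit of every curve that is not $(T,\Delta)$-almost periodic. The set $\{z\in Z_1:\mathcal C(z)\cap F_{\mathcal P}\ne\emptyset\}$ is closed, and its capacity is at most $J\operatorname{cap}F_{\mathcal P}$. This gives the last reduction. ∎

### 4.2. Virtually abelian labels

**Proposition 4.3.** *For every finite symmetric generating set $S\ni1$ and every $\eta>0$, there are $G$-invariant open sets $V_1,\dots,V_D\subset FS_S$ and locally constant $G$-maps $\lambda_i:V_i\to\Lambda$ with the following property. For every $T_1>0$ there is a closed $F\subset\Omega$ with $\operatorname{cap}F<\eta$ such that, whenever the orbit of $c$ misses $F$, the segment $\Phi_{[-T_1,T_1]}c$ lies in some $V_i$.*

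*Proof.* Keep the notation of Lemma 4.2 and put $T_*=T/10$. We fix $R$ at the end, depending only on $S$ and $\eta$.

*Step 1: approximate translations commute.* For a $1/R$-Lipschitz path $c$ in $E$ and $h\in\Gamma'$, put
$$e_h(c)=\min_{P\in\{1,\dots,\Delta\}}\ \max_{t\in\mathbb R}\bigl(\|c(t+P)-hc(t)\|-|t|/T_*\bigr),\qquad \Xi_\theta(c)=\{h:e_h(c)\le\theta\}.$$
By (1), each $P$ contributes at most one element to $\Xi_{1/10}(c)$. So this set has at most $\Delta$ elements.

Suppose $h,h'\in\Xi_{1/10}(c)$, with witnesses $P,P'$. Both $hh'c(0)$ and $h'hc(0)$ lie within $1/5+\Delta/T_*\le1/4$ of $c(P+P')$. By (1), $hh'=h'h$.

*Step 2: labels.* Let $\Lambda_0$ be the set of pairs $(\Xi,C)$, where $\Xi\subset\Gamma'$ is a finite commuting set and $C$ is a coset $\langle\Xi\rangle\gamma$ in $\Gamma$. The group $\Gamma$ acts by conjugating $\Xi$ and translating $C$ on the left. The stabilizer of $(\Xi,C)$ is the finitely generated abelian group $\langle\Xi\rangle$.

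Put $\kappa=1/(20(\Delta+1))$, and define
$$\psi_\Xi(c)=\Bigl(\min\bigl(\tfrac1{10},\inf_{h\notin\Xi}e_h(c)\bigr)-\max\bigl(\tfrac1{20},\sup_{h\in\Xi}e_h(c)\bigr)\Bigr)_+,$$
$$\chi_C(c)=\max_t\Bigl(\max_{\gamma\in C}c(t)(\gamma)-|t|/T_*\Bigr),\qquad \psi_{(\Xi,C)}=\min(\kappa,\psi_\Xi,\chi_C).$$
These functions are equicontinuous, and they are $2/T_*$-Lipschitz along the flow.

The number $\psi_\Xi(c)$ is the measure of the set of $\theta\in[\frac1{20},\frac1{10}]$ with $\Xi_\theta(c)=\Xi$. The sets $\Xi_\theta(c)$ are nested, so at most $\Delta+1$ of them occur in this range. Hence, for each $c$, only finitely many $\psi_{(\Xi,C)}(c)$ are nonzero, and at least one equals $\kappa$.

*Step 3: counting labels.* Suppose the projection of $c$ to $B$ is $(T,\Delta)$-almost periodic. By (1) and connectedness of $[-T/4,T/4]$, there are unique $h_{ji}\in\Gamma'$ with
$$\|c(t+P_j-P_i)-h_{ji}c(t)\|\le\tfrac1{100}\qquad(|t|\le T/4).$$
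Comparing at $t=0$ and $t=P_j$ gives $h_{j+1,0}=h_{j+1,j}h_{j,0}$. So every $h_{j,0}$ lies in the group $A$ generated by the $h_{i+1,i}$. These generators belong to $\Xi_{1/20}(c)$.

For $|t|\le T_*$, choose $j$ with $t-P_j\in[-T_*,-T_*+\Delta]$, and round $t-P_j$ to an integer $s$. Then $\|c(t)-h_{j,0}c(s)\|<1$. Fix for each $s$ an element $\gamma_s$ with $c(s)(\gamma_s)=1$. It follows that $\operatorname{supp}c(t)\subset A\gamma_sN$.

Thus the supports of all $c(t)$ with $|t|\le T_*$ lie in $O(\Delta)$ cosets $A\gamma$. Every $\Xi$ with $\psi_\Xi(c)>0$ generates a group containing $A$. Consequently only $O(\Delta^2)$ of the numbers $\psi_{(\Xi,C)}(c)$ are nonzero.

*Step 4: the sets $V_i$.* Let $G$ act on $X\times\Lambda_0$ by $g(v,\lambda)=(gv,g|_v\lambda)$. For $c\in FS_S$, define a function on this set by
$$\Psi(c)(v,\lambda)=\psi_\lambda(c_v).$$
It depends equivariantly on $c$. For $c\in Z$ its support has at most $D$ elements, where $D=O(J\Delta^2)=O(J^9)$.

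For $i\le D$, put $g_i=\operatorname{gap}_i\Psi$ and $V_i=\{g_i>0\}$. On $V_i$, the set $\operatorname{top}_i\Psi(c)$ is locally constant and equivariant. It contains all labels of value $\kappa$, so it projects onto $X$.

Consider any finite subset of $X\times\Lambda_0$ that projects onto $X$. Because $G\to\Gamma\wr\mathrm{Sym}(X)$ is injective, its pointwise stabilizer embeds in a finite product of finitely generated abelian groups. Its setwise stabilizer therefore lies in $\mathcal F$. The $G$-set of all such subsets thus maps equivariantly to $\Lambda$. Composing with $\operatorname{top}_i\Psi$ gives $\lambda_i$.

*Step 5: the set $F$.* Given $T_1$, put
$$A_i=\{z\in Z:g_i(z)\ge\kappa/D,\ \ g_i(\Phi_tz)=0\text{ for some }|t|\le T_1\}.$$
Since $g_i$ is $4/T_*$-Lipschitz along the flow, this closed set has $\ell$-gaps for $\ell=\kappa T_*/(8D)$. By Lemma 2.2, the orbits that meet $\bigcup A_i$ are all met by a closed set of capacity at most
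$$D/\ell=O(J^{18}J^4/J^{23})=O(1/J).$$
Let $F$ be the union of this set and the closed set provided by Lemma 4.2. Its capacity is $O(1/\log R)$, uniformly in $T_1$. Choose $R$ so large that this is less than $\eta$.

If the orbit of $z$ misses $F$, then $z\in Z$, so $g_i(z)\ge\kappa/D$ for some $i$. Since $z\notin A_i$, the function $g_i$ is positive on $\Phi_{[-T_1,T_1]}z$. ∎

**Corollary 4.4.** *For every such $S$ and every $n\ge1$ there is $D'$ with the following property. For each $j\ge1$ there are a continuous $G$-invariant function $\rho:FS_S\to[0,1]$ and continuous $G$-maps $f^0,f^1:FS_S\to W_{D'}$ such that:*

- *$\rho$ is $1/(100n)$-Lipschitz along the flow;*
- *$f^0$ is constant along flow segments in $\{\rho>0\}$;*
- *$f^1$ is $1/j$-Lipschitz along flow segments in $\{\rho<1\}$.*

*Proof.* Apply Proposition 4.3 with $\eta=1/(200n+2)$, and then take $T_1=4(D+1)j$. Choose an open set $U\supset F$ and a closed neighbourhood $F'$ of $\overline U$ with $\operatorname{cap}F'<\eta$. Take a continuous $\chi:\Omega\to[0,1]$ that equals $1$ on $U$ and is supported in $F'$. Define
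$$\rho(z)=\max_t\bigl(\chi(\Phi_tz)-|t|/(100n)\bigr).$$
Then $\{\rho<1\}$ misses $U$, and $\{\rho>0\}\subset A_0:=\Phi_{[-100n,100n]}F'$. By the capacity bound, $A_0$ contains no full orbit.

For any closed $A\subset\Omega$ containing no full orbit, take $\tau$ from Lemma 2.1. Let $\nu_A(c)$ be the $\ell^1$-normalization of $c(-\tau(c))$, regarded as a measure on $G=G/\{1\}\subset\Lambda$. This is a continuous $G$-map to $W_{|S|}$, and it is constant along flow segments in $A$. Put $f^0=\nu_{A_0}$.

By compactness, there are continuous $\chi_i:\Omega\to[0,1]$, supported in $V_i$, such that whenever the orbit of $z$ misses $U$, some $\chi_i$ equals $1$ on $\Phi_{[-T_1,T_1]}z$. Put
$$w_i(z)=\min_t\bigl(\chi_i(\Phi_tz)+|t|/T_1\bigr),\qquad w_0=\bigl(\tfrac12-\max_{i\ge1}w_i\bigr)_+ .$$
The closed set $A_1=\{z\notin U:\max_{i\ge1}w_i(z)\le\frac12\}$ contains no full orbit. Consider the measure
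$$w_0\,\nu_{A_1}+\sum_{i=1}^Dw_i\,\mathbf 1_{\lambda_i}.$$
It has mass at least $1/2$, and it is $(D+1)/T_1$-Lipschitz along flow segments outside $U$. Let $f^1$ be its normalization, and take $D'=D+|S|$. ∎

### 4.3. Reformulation in terms of graphs

A sequence $(Z_j)$ of graphs with $G$-action is *tame* if, for some $D$, there are $G$-maps from the vertices of $Z_j$ to $W_D$ that change by at most $1/j$ along each edge.

A double sequence $(Z_{n,j})$ is *decomposable* if there are $G$-invariant vertex sets $U^1_{n,j},U^2_{n,j},U^3_{n,j}$ such that:

- every ball of radius $n$ in $Z_{n,j}$ lies in one of the three sets;
- for fixed $n$ and $a$, the sequence of induced subgraphs $(U^a_{n,j})_j$ is tame.

Let $G_k$ be the ball of radius $k$ in a word metric on $G$. Apply Corollary 4.4 to $S=G_{2n}$, $n$ and $j$. By cocompactness, there is $\delta_{n,j}>0$ such that moving a distance at most $\delta_{n,j}$ in $FS_S$ changes $\rho$ by at most $1/(100n)$ and changes $f^0,f^1$ by at most $1/j$.

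From now on, $Z_{n,j}$ is the graph with vertex set $FS_{G_{2n}}$, in which $c$ and $c'$ are joined if
$$d_{FS}(c,c')\le\delta_{n,j}\qquad\text{or}\qquad c'\in\Phi_{[-1,1]}c .$$
Let $Z^{(2)}_{n,j}$ be the graph of unordered pairs of vertices, with repetition allowed. An edge of this graph moves each entry by at most one step.

**Lemma 4.5.** *Both $(Z_{n,j})$ and $(Z^{(2)}_{n,j})$ are decomposable.*

*Proof.* For $a=1,2,3$, let $U^a$ be the complement of the *wall* $\rho^{-1}[\frac{2a-1}7,\frac{2a}7]$. No edge joins the two sides of a wall. Using $f^1$ on the lower side and $f^0$ on the upper side shows that $U^a$ is tame.

An $n$-ball meets at most one wall, so any two $n$-balls together miss one of the three walls. This proves the first claim. For the second, use the sets of pairs with both entries in $U^a$, and average the two values of the map to $W$. ∎

## 5. Controlled algebra

### 5.1. The obstruction category

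Let $\mathcal A$ be an additive $G$-category, with involution when L-theory is considered. Define an additive $G$-category $\mathcal O$ as follows.

- An object is a family $(A_x,w_x,t_x)$ with $A_x\in\mathcal A$, $w_x\in W$ and $t_x\in\{1,2,\dots\}$. All $w_x$ lie in one finite face of $W$, and each value of $t_x$ occurs finitely often.
- A morphism is a matrix over $\mathcal A$. On its nonzero entries, $|t_x-t_{x'}|$ is bounded, and $\|w_x-w_{x'}\|\to0$ as $t_x\to\infty$.

Let $\mathcal O[G]$ have the same objects, with morphisms the finite sums $\sum f_g\,g$, where $f_g:gM\to M'$.

This category is equivalent to the obstruction category $\mathcal O^G(E_{\mathcal F}G,\mathrm{pt};\mathcal A)$ of [BLR, BL]. The equivalence restricts an invariant object over $G\times W\times[1,\infty)$ to $\{1\}\times W\times[1,\infty)$ and rounds the last coordinate. Over a finite face, equivariant continuous control is the metric condition above.

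We use the following published facts.

**(F1)** If $K_*(\mathcal O[G])=0$, then the K-theoretic assembly map for $\mathcal F$ is an isomorphism [BLR, §3]. If $L_0(\mathcal O[G])=0$ for all $\mathcal A$, then the L-theoretic assembly maps for $\mathcal F$ are isomorphisms in all degrees [BL, Theorem 5.2].

**(F2)** Both theories commute with filtered colimits, vanish on categories with an Eilenberg swindle, and take Karoubi filtrations to fibre sequences [BL, §5].

**(F3)** K-theory commutes with products of additive categories [Ca, KW].

**(F4)** The groups $L^h_*$ commute with products. They agree with $L_*$ for a category whose groups $K_i$ vanish for all $i\le0$ [CP, R2, Wi].

Call a category *acyclic* if its K-theory vanishes and, in the case with involution, its L-theory vanishes too. The *reduced product* of a sequence of categories $\mathcal C_n$ is $\operatorname{colim}_k\prod_{n\ge k}\mathcal C_n$. By (F2)–(F4), a reduced product of acyclic categories is acyclic.

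For $w\in W$, let $\mathsf S_w:\mathcal O\to\mathcal O$ replace $(A_x,w_x,t_x)$ by the family
$$\bigl(A_x,\ (1-s)w_x+sw,\ t_x+k\bigr)_{k\ge0},\qquad s=\min(1,k/t_x),$$
and act diagonally on morphisms. The control condition is preserved: the position is $w$ once $k\ge t_x$, and a bounded change of $k$ or $t_x$ changes $s$ by $O(1/t_x)$. For the same reason, shifting $k$ gives a natural isomorphism $\mathrm{id}\oplus\mathsf S_w\cong\mathsf S_w$. These swindles respect the involution, and $g\mathsf S_w=\mathsf S_{gw}g$.

### 5.2. A vanishing theorem

For a $G$-graph $Z$, let $\mathcal O[G,Z]$ be the category of finite families $(M_x,z_x)$, with $M_x\in\mathcal O$ and $z_x$ a vertex of $Z$. Its morphisms are matrices over $\mathcal O[G]$. The *propagation* of a morphism is the largest graph distance $d(z_{x'},gz_x)$ for which the entry from $x$ to $x'$ has a nonzero coefficient at $g$.

For a sequence $Z_\bullet$ of graphs, let $\mathcal D(Z_\bullet)$ be the subcategory of the reduced product consisting of morphisms of uniformly bounded propagation. For a double sequence, take the reduced product first over $j$ and then over $n$, and require a bound independent of both indices. Thus "almost all $(n,j)$" means all large $n$ and, for each such $n$, all large $j$.

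Write $\mathcal D(\mathrm{pt})$ for the category of the double sequence of one-point graphs. The diagonal functor
$$\operatorname{diag}:\mathcal O[G]\to\mathcal D(\mathrm{pt})$$
is injective on K- and L-groups. Indeed, a class killed by the diagonal into a reduced product is already killed in some $\prod_{n\ge k}$, and one can project to a factor. Apply this twice.

**Proposition 5.1.** *For a decomposable double sequence $Z_\bullet$, the forgetful functor $\mathcal D(Z_\bullet)\to\mathcal D(\mathrm{pt})$ induces zero on all K- and L-groups.*

*Proof.* A *big family* $\mathbf A=(A^r)_{r\ge0}$ consists of $G$-invariant vertex sets $A^r$ in each of the graphs, such that $A^{r+1}$ contains the $1$-neighbourhood of $A^r$. Let $\mathcal D(\mathbf A)$ be the full subcategory of objects supported in $A^r$ for some $r$. Unions and intersections of big families are taken termwise.

Splitting objects according to their supports gives Karoubi filtrations and an equivalence
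$$\mathcal D(\mathbf A)/\mathcal D(\mathbf A\cap\mathbf A')\simeq\mathcal D(\mathbf A\cup\mathbf A')/\mathcal D(\mathbf A').$$
By (F2), both theories satisfy Mayer–Vietoris for big families.

We first show that $\mathcal D(Z_\bullet)$ is acyclic for a tame single sequence, with maps $f_j:Z_j\to W_D$. The sets $\{\operatorname{gap}_if_j\ge D^{-2}\}$, for $i\le D$, cover $Z_j$. Let $\mathbf A_i$ be the big family of neighbourhoods of the $i$-th set.

On a neighbourhood of any fixed radius, and for large $j$, the barycentre $w(z)\in W$ of $\operatorname{top}_if_j(z)$ is defined and equivariant. For a morphism of bounded propagation and large $j$, we have $w(z_{x'})=gw(z_x)$ on every nonzero coefficient. Hence
$$(M,z)\longmapsto(\mathsf S_{w(z)}M,z)$$
is a swindle on $\mathcal D(\mathbf A\cap\mathbf A_i)$, for every big family $\mathbf A$. Induction with Mayer–Vietoris shows that $\mathcal D(\mathbf A\cap(\mathbf A_1\cup\dots\cup\mathbf A_i))$ is acyclic for all $i$ and $\mathbf A$. This proves the claim.

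Now take a decomposable double sequence. For $a=1,2,3$, let $\mathbf A_a$ be the big family of neighbourhoods of the set of vertices whose $n$-ball lies in $U^a_{n,j}$. By Mayer–Vietoris, the K- or L-spectrum of $\mathcal D(Z_\bullet)$ is the homotopy colimit of the spectra of
$$\mathcal D\Bigl(\bigcap_{a\in I}\mathbf A_a\Bigr),\qquad\emptyset\ne I\subset\{1,2,3\}.$$

Put $U^I=\bigcap_{a\in I}U^a$. For a fixed morphism in the displayed category and large $n$, the paths witnessing its propagation bound lie in $U^I_{n,j}$. So the forgetful functor on this category factors through the reduced product, over $n$, of the categories $\mathcal D((U^I_{n,j})_j)$.

Each sequence $(U^I_{n,j})_j$ is tame, so this reduced product is acyclic. The factorizations are strictly compatible as $I$ varies. The map in the proposition therefore factors through a homotopy colimit of contractible spectra. ∎

## 6. The transfer

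We show that diagonal classes lift along the forgetful functor. Write $i=(n,j)$, and use the graphs $Z_i$ and constants $\delta_i$ of §4.3.

### 6.1. The fibre

Choose $T_i\ge2$ with $2^{2-T_i}\le\delta_i$. For $0\le k\le n$, let $Y_i^k\subset FS_{G_{2n}}$ consist of the paths $y$ that are constant on $(-\infty,-T_i]$ and on $[T_i,\infty)$, and that satisfy $\operatorname{supp}y(-T_i)\subset G_k$.

Let $C_i^k$ be the subcomplex of the singular chain complex of $Y_i^k$ spanned by the simplices whose image has diameter at most $k$ in the graph $Z_i$. Locate each simplex at its first vertex. For fixed $k$, this is defined for almost all $i$. The group $G$ acts strictly on the ind-system
$$C=(C^1\subset C^2\subset\cdots),$$
and the locations are equivariant.

We call a map or homotopy of such systems *bounded* if it takes each $k$-th term into some $k'$-th term and moves locations by a bounded distance. Both bounds may depend on $k$, but not on $i$. A single sequence of complexes is regarded as a constant ind-system.

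**Lemma 6.1.** *There are simplicial chain complexes $P=(P_i)$ of finite triangulated cubes, with bases located in $Z_i$ and with bounded differentials, such that $P$ and $C$ are boundedly chain homotopy equivalent.*

*Proof.* Fix $i$ and write $T=T_i$.

*Reduction to $Y^0$.* For $y\in Y^k$ put $x=y(-T)$. The path
$$s\longmapsto\max\bigl(\min(1,2-s)\,\mathbf 1_1,\ \min(1,s)\,x\bigr),\qquad 0\le s\le2,$$
is $1$-Lipschitz, is supported in $G_k$, and runs from $\mathbf 1_1$ to $x$.

For $0\le u\le2$, define $r_uy$ on $[-T,T]$ by following the last $u$ units of this path and then following $y$, stopping at time $T$. Extend it by constants. Then $r_0=\mathrm{id}$, each $r_u$ preserves $Y^k$ and $Y^0$, and $r_2Y^k\subset Y^0$. The formula does not depend on $k$. Moreover $d_{FS}(r_uy,\Phi_{-u}y)\le\delta_i$, so $r_u$ moves points by at most $2$ in $Z_i$.

*$Y^0$ is a compact absolute retract.* All its paths are supported in one finite set $G'\subset G$. So $Y^0$ is a closed subset of the compact convex set of $1$-Lipschitz paths $[-T,T]\to[0,1]^{G'}$ starting at $\mathbf 1_1$.

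For $y$ in this convex set, let $e$ be the maximum over $t$ of the distance from $y(t)$ to $E_{G_{2n}}(G)\cap[0,1]^{G'}$. If $e<1/2$, apply to each coordinate the function
$$s\longmapsto\min\bigl(1,(s-e)_+/(1-2e)\bigr),$$
and slow the path by the factor $1-2e$. This retracts a neighbourhood of $Y^0$ onto $Y^0$, so $Y^0$ is an absolute neighbourhood retract. Slowing paths to a stop contracts it, so it is an absolute retract.

*A finite model.* By the theorems of Edwards and Chapman [Ch], the product of a compact absolute retract with the Hilbert cube $I^\infty$ is homeomorphic to $I^\infty$. So there is a map $\pi:I^\infty\to Y^0$ with a section $\sigma$ such that $\sigma\pi$ is fibrewise homotopic to the identity.

Let $Q\subset I^\infty$ be a finite-dimensional coordinate cube, with projection $\operatorname{pr}$. Put $q=\pi|_Q$ and $p=\operatorname{pr}\circ\,\sigma$. Take $\dim Q$ large. By uniform continuity of $\pi$, there are homotopies $qp\simeq\mathrm{id}$ and $pq\simeq\mathrm{id}$ whose tracks have diameter at most $\delta_i$ in $Y^0$. For the second homotopy, tracks are measured after applying $q$.

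Triangulate $Q$ so that the $q$-images of simplices have diameter at most $\delta_i$. Order the vertices, and let $P_i$ be the simplicial chain complex, located using $q$. The inclusion of $P_i$ into singular chains is a quasi-isomorphism on every subcomplex of $Q$. Induction on degree therefore gives a chain retraction onto $P_i$ and a homotopy to the identity, both taking each singular simplex into the smallest subcomplex containing its image.

Combine these maps with $q_*$, $(pr_2)_*$ and the prism operators of the homotopies above. On $C^k$, all resulting displacements and simplex diameters are bounded in terms of $k$ alone. ∎

### 6.2. K-theory

The lengths of the $P_i$ need not be bounded, so we need one more lemma.

Let $\mathcal D^{\mathrm{ch}}(Z_\bullet)$ be the following dg category. Its objects are sequences of bounded chain complexes in $\mathcal O[G,Z_i]$, with a common lower bound on degrees and a common bound on the propagation of the differentials. Its morphisms are sequences of graded maps of bounded propagation, identified when they agree for almost all $i$.

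**Lemma 6.2.** *For any double sequence of $G$-graphs, $\mathcal D(Z_\bullet)\to\mathcal D^{\mathrm{ch}}(Z_\bullet)$ is a K-theory equivalence.*

*Proof.* We use the standard invariance, additivity and localization properties of the nonconnective K-theory of dg categories [Ke, §5].

The complexes of uniformly bounded length form $\mathrm{Ch}^b(\mathcal D)$, whose K-theory is that of $\mathcal D$. Let $\mathcal G$ be obtained from $\mathcal D^{\mathrm{ch}}$ by dividing out the morphisms that vanish above some degree independent of $i$.

We claim that $H^0\mathcal G$ is the Verdier quotient of $H^0\mathcal D^{\mathrm{ch}}$ by $H^0\mathrm{Ch}^b(\mathcal D)$. Let $A'\to\sigma_{\ge k}A'$ be the brutal truncation. Its fibre lies in $\mathrm{Ch}^b(\mathcal D)$, and
$$\operatorname{Hom}_{\mathcal G}(A,A')=\operatorname{colim}_k\operatorname{Hom}(A,\sigma_{\ge k}A').$$
This colimit vanishes for $A\in\mathrm{Ch}^b(\mathcal D)$. Hence it computes morphisms in the Verdier quotient, as claimed.

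On $\mathcal G$ there is a dg endofunctor
$$\mathsf SA=\sigma_{\ge0}\bigoplus_{k\ge0}A_{*+2k}.$$
The sum is finite for each $i$, and propagation is unchanged. We have $\mathsf S\cong\mathrm{id}\oplus\mathsf S[-2]$. A double shift acts as the identity on K-theory, so $K_*(\mathcal G)=0$. Localization finishes the proof. ∎

Now enlarge $\mathcal D^{\mathrm{ch}}$ by allowing infinite families, column-finite matrices, and complexes that are unbounded above. Form sequential ind-objects in this enlargement, with morphism complexes $\lim_k\operatorname{colim}_{k'}\operatorname{Hom}$. Let $\mathcal E(Z_\bullet)$ be the full dg subcategory of those that are homotopy equivalent to objects of $\mathcal D^{\mathrm{ch}}(Z_\bullet)$. We impose a sufficiently large cardinality bound to keep it small.

The inclusion $\mathcal D^{\mathrm{ch}}\subset\mathcal E$ is a quasi-equivalence. So $K_*(\mathcal D)\cong K_*(\mathcal E)$, both for $Z_\bullet$ and for $\mathrm{pt}$, compatibly with forgetting locations.

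By Lemma 6.1, the formulas
$$M\longmapsto M\otimes C,\qquad \sum f_g\,g\longmapsto\sum f_g\,g\otimes g_*$$
define a dg functor $\mathcal O[G]\to\mathcal E(Z_\bullet)$. After forgetting locations, the $G$-invariant augmentation $C\to\mathbb Z$ gives a natural transformation from this functor to the diagonal. It is a homotopy equivalence, because each $P_i$ is the chain complex of a cube.

Thus $\operatorname{diag}_*$ factors through $K_*(\mathcal D(Z_\bullet))\to K_*(\mathcal D(\mathrm{pt}))$. This map is zero by Lemma 4.5 and Proposition 5.1. Since $\operatorname{diag}_*$ is injective,
$$K_*(\mathcal O[G])=0.\tag{2}$$

### 6.3. L-theory

We combine the multiplicative hyperbolic form of [BL] with Ranicki's instant surgery obstruction [R1]. We give the details, since our complexes have unbounded length.

By (2) and (F4), every $x\in L_0(\mathcal O[G])$ is represented by a quadratic form $(M,\psi)$. Here $\psi=\sum\psi_g\,g:M\to M^*$, and $\varphi=\psi+\psi^*$ is invertible.

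Let $a:P\to C$ and $b:C\to P$ be the equivalences of Lemma 6.1, and put $\pi_g=b\,g_*\,a:P\to P$. This map takes a basis element located at $z$ to basis elements at bounded distance from $gz$. There are homotopies $\pi_g\pi_h\simeq\pi_{gh}$ and $\pi_1\simeq\mathrm{id}$, bounded in the same sense.

Put $\mathsf D=\operatorname{Hom}(P,P)$. Locate each matrix unit in $Z_i^{(2)}$, at the unordered pair of the locations of its row and column. The supertrace form $\mu(u,v)=\operatorname{str}(uv)$ is graded symmetric and unimodular, and it has propagation zero. The chain maps $\mathsf D_g(u)=\pi_gu\,\pi_{g^{-1}}$ form a bounded homotopy action and satisfy
$$\mu(\mathsf D_gu,v)=\mu(u,\mathsf D_{g^{-1}}v).$$

Regard $\mathsf M=M\otimes\mathsf D$ as a possibly unbounded chain complex in $\mathcal D(Z^{(2)}_\bullet)$. Define the chain map
$$\Psi=\sum\psi_g\,g\otimes\mu\mathsf D_g:\mathsf M\to\mathsf M^{-*}.$$
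Then $\Psi+\Psi^*=\sum\varphi_g\,g\otimes\mu\mathsf D_g$. This is a homotopy equivalence, with inverse $\sum(\varphi^{-1})_g\,g\otimes\mathsf D_g\mu^{-1}$.

Work in the idempotent completion, which does not change $L$. On $\mathsf M_0\oplus(\mathsf M_{-1})^*$ consider the form
$$\theta\bigl((u,\xi),(u',\xi')\bigr)=\Psi_0(u,u')+\xi'(\partial u).$$
Up to signs, $\theta+\theta^*$ is a differential in the contractible mapping cone of $\Psi+\Psi^*$. Its kernel is therefore a direct summand, equal to the image of the preceding differential. On a complement it is split injective and self-dual, hence invertible.

Elements of the kernel have the form $(\partial y,\xi)$. The form $\theta$ vanishes on pairs of such elements, because $\Psi$ is a chain map. So $\theta$ induces a nonsingular quadratic form on the quotient by the kernel. Let
$$\tilde x\in L_0(\mathcal D(Z^{(2)}_\bullet))$$
be its class.

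Now forget the locations. Each $\mathsf D_i$ is the direct sum of $\mathbb Z\cdot\mathrm{id}$ and a contractible complex. We may therefore write
$$\mathsf M_0=M\oplus B_0\oplus B_{-1},\qquad \mathsf M_{-1}=B_{-1}\oplus B_{-2},$$
where $B_0$ consists of the boundaries and $\partial:\mathsf M_0\to\mathsf M_{-1}$ is the projection onto $B_{-1}$. The restriction of $\Psi_0$ to $M$ is $\psi$, because
$$\mu(\mathsf D_g\mathrm{id},\mathrm{id})=\operatorname{str}(\pi_g\pi_{g^{-1}})=1.$$

The kernel of $\theta+\theta^*$ projects isomorphically onto $B_0\oplus B_{-2}^*$. Hence $M\oplus B_{-1}\oplus B_{-1}^*$ is a complement to it. In this complement, $B_{-1}^*$ is a sublagrangian whose reduction is $(M,\psi)$. So $\tilde x$ maps to $\operatorname{diag}_*x$.

Lemma 4.5 and Proposition 5.1 give $\operatorname{diag}_*x=0$, and hence $x=0$. Thus $L_0(\mathcal O[G])=0$ for every $\mathcal A$.

Together with (2) and (F1), this shows that both assembly maps for $\mathcal F$ are isomorphisms. By the reductions in §1, Theorems B and A follow. ∎
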